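\documentclass{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}^{m}(b)}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title[Robin heat content and moment spectra]
{Isoperimetric comparison of the Robin heat content\\ and exit time moment spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J35; Secondary 35P15, 49Q10, 53C21}
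\keywords{Robin boundary condition, heat content, moment spectrum, Green operator,
model spaces, Barta inequality, isoperimetric inequalities}

\begin{abstract}
We prove that among bodies of equal volume which cool according to Newton's law
from a uniform temperature, the ball retains the most heat at every time. This
holds in all dimensions, for all positive Robin parameters, in all space forms,
and more generally in manifolds whose isoperimetry is controlled by a balanced
model space. Consequently the ball maximizes the whole Robin moment spectrum.
The inequalities of Bossel--Daners and Bucur--Giacomini are the large time limit
and the time integral of the theorem. In Euclidean space we also prove a
quadratic stability estimate which is uniform in time. The proofs rest on the
monotonicity of quotients of Green iterates on model balls.
\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

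Let $N^m$, $m\geq2$, be a connected Riemannian manifold and fix $\beta>0$. By a
\emph{domain} we mean a nonempty precompact open set $D$ with Lipschitz boundary
and $\overline D\neq N$. It need not be connected. If $D$ starts at temperature
one and cools by Newton's law into a medium at temperature zero, then its
temperature solves the Robin problem
\begin{equation}\label{eqHeat}
\begin{aligned}
\partial_t u&=\Delta u&&\text{in }D,\\
\partial_\nu u+\beta u&=0&&\text{on }\partial D,\\
u(0,\cdot)&=1,
\end{aligned}
\end{equation}
where $\nu$ is the outer normal. The \emph{Robin heat content} of $D$ is
\[
Q_D(t)=\int_D u(t,\cdot).
\]

The function $u$ is also the survival probability of reflected Brownian motion,
killed at rate $\beta$ in its boundary local time. The moments of the lifetime of
this process solve the hierarchy
\begin{equation}\label{eqHierarchy}
u_0=1,\qquad \Delta u_k+k\,u_{k-1}=0\ \text{ in }D,\qquad
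\partial_\nu u_k+\beta u_k=0\ \text{ on }\partial D.
\end{equation}
We call the numbers $\A_k(D)=\int_Du_k$ the \emph{Robin moment spectrum} of $D$.
Thus $\A_1(D)$ is the Robin torsional rigidity. The first Robin eigenvalue is
denoted by $\lambda_1(D)$.

Under the Dirichlet condition it is classical that, for given volume, the ball
maximizes the heat content at each time, and hence every moment. This follows
from the rearrangement inequality of Brascamp, Lieb and Luttinger \cite{BLL}, or
by iterating comparison theorems of Talenti's type \cite{Ta,Ban}. For Riemannian
versions see \cite{BS,Mc,GP}. We are concerned with the same question for
\eqref{eqHeat}.

\begin{problem}
Among domains of given volume, does the ball maximize $Q_D(t)$ for every $t>0$?
Does it at least maximize every $\A_k(D)$?
\end{problem}

Several consequences of a positive answer are known. As $t\to0$ one gets the
isoperimetric inequality. As $t\to\infty$ one gets the minimality of the ball for
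$\lambda_1$, proved by M.-H.~Bossel in the plane \cite{Bo} and by D.~Daners in all
dimensions \cite{Da}; see also \cite{BD}. Integration in time gives the
Saint-Venant inequality for $\A_1$, due to D.~Bucur and A.~Giacomini \cite{BG}.
The closest earlier work is that of A.~Alvino, C.~Nitsch and C.~Trombetti
\cite{ANT}, who compare certain Lorentz norms of solutions of the Robin Poisson
problem. Their $L^2$ estimates cover $\A_2=2\int u_1^2$ and, in the plane, also
$\A_4$. Results of these kinds were carried over to manifolds in \cite{CCL,CLW}.
To our knowledge, the problem has remained open for fixed $t$ and for general
$k$, even in the plane.

Both Dirichlet proofs break down for finite $\beta$. The examples in \cite{ANT}
show that Talenti's comparison is false for general sources, so it cannot simply
be iterated. An inequality for path integrals as in \cite{BLL} would make the ball
maximize the heat trace as well. That is false for small times, because the
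boundary area enters the Robin trace expansion with a positive sign \cite{BrG}.

Our starting point is the work of A.~Hurtado, S.~Markvorsen and V.~Palmer
\cite{HMP}. Building on an argument of S.~Sato \cite{Sa}, they iterate the
Dirichlet Green operator of a rotationally symmetric ball on the constant
function. They show that the quotients of successive iterates are monotone in the
radius and that the normalized iterates tend to the ground state, which they then
transplant and insert in Barta's inequality. We prove the same monotonicity under
the Robin condition, and we transplant the \emph{quotients themselves}, as weights.

\subsection{A first look at the results}

We answer both questions affirmatively. Let $\K$ be the simply connected space
form of curvature $b\in\R$.

\begin{theoremA}\label{thmA}
Let $D\subset\K$ be a domain and let $B$ be a geodesic ball of the same volume.
Then for all $\beta>0$, $t>0$ and $k\geq1$,
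\[
Q_D(t)\leq Q_B(t)\qquad\text{and}\qquad \A_k(D)\leq\A_k(B).
\]
If equality holds for a single $t$ or a single $k$, then $D$ is a geodesic ball.
\end{theoremA}

No restriction on the volume is needed on the sphere. The general statement,
Theorem~\ref{thmMain}, assumes only an isoperimetric inequality relative to a
model space and a balance condition on the model. Here is one case.

\begin{theoremA}\label{thmB}
Let $N^m$ be closed with $\operatorname{Ric}\geq(m-1)b>0$, and put
$\theta=\Vol(N)/\Vol(\K)$. Alternatively, let $N^m$ be complete with
$\operatorname{Ric}\geq0$ and asymptotic volume ratio $\theta>0$, and put $b=0$.
If $D\subset N$ is a domain and $B\subset\K$ is a ball with
$\Vol(D)=\theta\Vol(B)$, then for all $t>0$ and $k\geq1$,
\[
Q_D(t)\leq\theta\,Q_B(t)\qquad\text{and}\qquad \A_k(D)\leq\theta\,\A_k(B).
\]
\end{theoremA}

Cartan--Hadamard manifolds and minimal submanifolds are discussed in
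Remark~\ref{remExamples}. In Euclidean space we can also measure the loss. The
Fraenkel asymmetry of $E\subset\R^m$ is
$\alpha(E)=\min\Vol(E\triangle B)/\Vol(E)$, where $B$ runs over the balls with the
volume of $E$.

\begin{theoremA}\label{thmC}
There is $c_m>0$, depending only on $m$, such that every domain $D\subset\R^m$ with
the volume of the ball $B$ of radius $R$ satisfies
\[
Q_D(t)\leq e^{-\kappa\,\alpha(D)^2\,t}\,Q_B(t)\quad\text{for all }t>0,
\qquad \kappa=c_m\,\frac{\beta}{R}\,e^{-9\beta R}.
\]
The power $2$ cannot be lowered.
\end{theoremA}

Letting $t\to\infty$ we get $\lambda_1(D)\geq\lambda_1(B)+\kappa\,\alpha(D)^2$. This
is the quantitative inequality of Bucur, Ferone, Nitsch and Trombetti
\cite{BFNT}; see \cite{BGN} for its analogue for $\A_1$.

Our theorems concern integrals of the temperature. We make no claim about the
pointwise comparison of its rearrangement with the temperature of the ball.

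\subsection{Outline of the paper}
Section~\ref{secPre} fixes the comparison setting. In Section~\ref{secModel} we
prove the monotonicity of the quotients on model balls. Section~\ref{secComp}
contains a weighted inequality of Barta type, the general comparison theorem, and
the proofs of Theorems~\ref{thmA}, \ref{thmB} and \ref{thmC}.

\section{Preliminaries and comparison setting}\label{secPre}

\subsection{The Robin heat flow}

Let $L$ be the self-adjoint operator on $L^2(D)$ associated with the form
\[
\mathcal E(f,g)=\int_D\langle\nabla f,\nabla g\rangle+\beta\int_{\partial D}fg,
\qquad f,g\in H^1(D).
\]
Boundary values are always Sobolev traces. The operator $L$ has compact resolvent,
and $\lambda_1(D)>0$. The operators $e^{-tL}$ and $(1+hL)^{-1}$, $h>0$, preserve the
inequalities $f\geq0$ and $f\leq1$; see \cite[Chapters 2 and 4]{Ou}.

The solution of \eqref{eqHeat} is $u(t)=e^{-tL}1$. It is smooth on
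$(0,\infty)\times D$. As an $L^2$-valued map it is continuous for $t\geq0$ and smooth
for $t>0$. Self-adjointness and the formula $u_k=k!\,L^{-k}1$ give
\begin{equation}\label{eqBasic}
Q_D(2t)=\int_Du(t)^2,\qquad \A_k(D)=k\int_0^\infty t^{k-1}Q_D(t)\,dt\quad(k\geq1).
\end{equation}

\begin{definition}
A bounded function $u\in C^\infty(D)$ in the domain of $L$ is \emph{admissible} if
$u>0$ and $Lu=-\Delta u>0$ in $D$.
\end{definition}

\begin{lemma}\label{lemAdm}
For each $t>0$ the function $u(t)$ is admissible and $u(t)\leq1$.
\end{lemma}

\begin{proof}
We have $0\leq u\leq1$ and $u(t+h)=e^{-tL}u(h)\leq u(t)$. So $F=Lu=-\partial_tu$ is a
nonnegative solution of the heat equation. Suppose that $F(t_0)$ vanishes at a point
of a component $D_0$ of $D$. By the strong maximum principle $F=0$, and hence $u=1$,
on $(0,t_0]\times D_0$. Testing with the indicator function of $D_0$ gives
$0=\beta\Vol(\partial D_0)$, which is false. Thus $F>0$. Being nonnegative and
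strictly decreasing in time, $u$ is positive.
\end{proof}

\subsection{Model spaces}

A \emph{model space} $M_w^m$ is a smooth rotationally symmetric manifold with metric
$dr^2+w(r)^2g_{\mathbb S^{m-1}}$, $0\leq r<R_0$. We write $\eta_w=w'/w$, and $B_r^w$
for the centered ball of radius $r$. Fix $R<R_0$ and $\theta>0$, and put
\[
S(r)=\theta\Vol(\partial B_r^w),\qquad V(r)=\theta\Vol(B_r^w)=\int_0^rS.
\]
Radial functions satisfy $\Delta f=(Sf')'/S$. For a positive smooth radial function
$f$ we define the \emph{logarithmic slope} $\ell_f=-f'/f$. Then
\begin{equation}\label{eqRiccati}
-\frac{\Delta f}{f}=\frac{(S\ell_f)'}{S}-\ell_f^2 .
\end{equation}

Let $v_\infty$ be the positive first Robin eigenfunction of $B_R^w$ with
$v_\infty(0)=1$, and let $\lambda$ be its eigenvalue. It is radial. It is positive at
$r=R$ too, since otherwise the boundary condition would give
$v_\infty(R)=v_\infty'(R)=0$. Since $Sv_\infty'=-\lambda\int_0^rSv_\infty$, its slope
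$\ell_\infty=\ell_{v_\infty}$ is positive on $(0,R]$. Moreover $\ell_\infty(R)=\beta$.

\subsection{The balance condition}

\begin{definition}
The ball $B_R^w$ is \emph{$\beta$-balanced} if $\ell_\infty\leq\beta$ on $[0,R]$.
\end{definition}

This condition already appears in Bossel's method. It is known to hold in space
forms \cite{BD,CCL}, and we include the short proof.

\begin{lemma}\label{lemBalance}
If $\eta_w'\leq0$ on $(0,R]$, then $\ell_\infty$ is increasing, so $B_R^w$ is
$\beta$-balanced for every $\beta>0$. This applies to all balls in $\K$. In $\R^m$ we
have moreover $\ell_\infty(r)\leq\beta r/R$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_\infty$. By \eqref{eqRiccati},
$\ell'=\lambda+\ell^2-(m-1)\eta_w\ell$. Hence $\ell'(0)=\lambda/m>0$ and
\[
\ell''=\big(2\ell-(m-1)\eta_w\big)\ell'-(m-1)\eta_w'\ell
\geq\big(2\ell-(m-1)\eta_w\big)\ell'.
\]
So $\ell'$ stays positive on $(0,R]$. In $\K$ we have $\eta_w'=-1/w^2$. In $\R^m$,
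\[
\frac{\ell(r)}{r}=\lambda\int_0^1s^{m-1}\frac{v_\infty(sr)}{v_\infty(r)}\,ds
=\lambda\int_0^1s^{m-1}\exp\Big(r\int_s^1\ell(r\sigma)\,d\sigma\Big)ds ,
\]
which increases with $r$.
\end{proof}

\subsection{Comparison constellations}

We denote by $\Per(E)$ the perimeter of $E$ in $N$, including the part which lies on
$\partial D$.

\begin{definition}
The triple $\{D,B_R^w,\theta\}$ is an \emph{isoperimetric constellation} if
$\Vol(D)=V(R)$ and
\begin{equation}\label{eqIso}
\Per(E)\geq S(r)\quad\text{for every measurable }E\subset D\text{ with }\Vol(E)=V(r).
\end{equation}
\end{definition}

\begin{remark}\label{remExamples}
Condition \eqref{eqIso} holds for every domain in the following situations. In each
of them the model balls are balanced by Lemma~\ref{lemBalance}.
\begin{enumerate}
\item $N=M_w^m=\K$ and $\theta=1$. This is the classical isoperimetric inequality, in
which equality characterizes geodesic balls.
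\item $N$, $b$ and $\theta$ are as in Theorem~\ref{thmB}, and $M_w^m=\K$. These are the
inequalities of L\'evy--Gromov \cite[Appendix C]{Gr} and Brendle \cite{Br2}.
\item $N^m$ is a minimal submanifold of $\R^{m+2}$, $M_w^m=\R^m$ and $\theta=1$
\cite{Br1}.
\item $N$ is a Cartan--Hadamard manifold with sectional curvatures at most $b\leq0$,
$M_w^m=\K$ and $\theta=1$, provided that $m=2$ (Weil and Bol, see \cite{Ban}), $m=3$
\cite{Kl}, or $m=4$ and $b=0$ \cite{Cr}.
\end{enumerate}
Recent preprints extend (4) to $m\leq9$ with $b=0$ \cite{CGW}, and to all $m$ and all
$b\leq0$ \cite{OAI}. Our comparison theorem applies in that generality once these
results are granted. None of our proofs uses them.
\end{remark}

\subsection{Transplantation along level sets}

Let $\{D,B_R^w,\theta\}$ be an isoperimetric constellation. Let $\mathcal R$ be the
class of measurable maps $\rho:D\to[0,R]$ which push the volume forward to
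$S(r)\,dr$. These maps will replace the distance from a pole.

Let $u$ be admissible and $c_*=\sup u$. For $0\leq c\leq c_*$ define
\[
\mu(c)=\Vol\{u>c\},\qquad r(c)=V^{-1}(\mu(c)),\qquad \rho_u=r\circ u,
\]
and, with areas measured in dimension $m-1$,
\[
P_i(c)=\Vol(D\cap\{u=c\}),\quad P_e(c)=\Vol(\partial D\cap\{u>c\}),\quad
A(c)=\int_{D\cap\{u=c\}}|\nabla u| .
\]

\begin{lemma}\label{lemLevel}
The function $r(c)$ is absolutely continuous and $\rho_u\in\mathcal R$. Moreover:
\begin{enumerate}
\item For every bounded Borel function $h$ on $[0,R]$,
\begin{equation}\label{eqTwoWays}
\int_Du^2h(\rho_u)=\int_0^{c_*}2c\Big(\int_0^{r(c)}hS\Big)dc
=\int_0^{c_*}c^2\,(hS)(r(c))\,|r'(c)|\,dc .
\end{equation}
\item If $h$ is also nonincreasing, then
$\int_Du^2h(\rho)\leq\int_Du^2h(\rho_u)$ for all $\rho\in\mathcal R$.
\item For almost every $c\in(0,c_*)$,
\begin{gather}
P_i(c)^2\leq A(c)\,S(r(c))\,|r'(c)|,\label{eqCS}\\
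P_i(c)+P_e(c)=\Per\{u>c\}\geq S(r(c)),\label{eqPer}\\
\int_{\{u>c\}}Lu=A(c)+\beta\int_{\partial D\cap\{u>c\}}u.\label{eqFlux}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
The Hessian of $u$ vanishes almost everywhere on $\{\nabla u=0\}$. Since $\Delta u<0$,
this set is null. By the coarea formula $\mu$ is therefore absolutely continuous,
with $-\mu'(c)=\int_{D\cap\{u=c\}}|\nabla u|^{-1}$ almost everywhere. As $V^{-1}$ is
absolutely continuous and $\mu$ is monotone, $r$ is absolutely continuous. It
maps $[0,c_*]$ onto $[0,R]$, and $-\mu'=S(r)|r'|$. This gives the last expression in
\eqref{eqTwoWays} and, by the Cauchy--Schwarz inequality, \eqref{eqCS}.

Next,
\[
\{\rho_u<r(c)\}\subset\{u>c\}\subset\{\rho_u\leq r(c)\}.
\]
The outer two sets differ by the preimage under $u$ of an interval on which $\mu$ is
constant, and this preimage is null. Hence all three sets have volume $V(r(c))$. So
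$\rho_u\in\mathcal R$, and writing $u^2=\int_0^u2c\,dc$ gives the first equality in
\eqref{eqTwoWays}.

If $h$ is nonincreasing, $\rho\in\mathcal R$ and $\Vol(E)=V(r)$, then
\[
\int_Eh(\rho)\leq\int_D\big(h(\rho)-h(r)\big)_++h(r)V(r)=\int_0^rhS .
\]
Taking $E=\{u>c\}$ and integrating against $2c\,dc$ proves (2).

For $0\leq c_1<c_2$, extend $f=\min\{(u-c_1)_+,\,c_2-c_1\}$ by zero outside $D$. Since
$\partial D$ is Lipschitz, the extension has total variation
$\int_D|\nabla f|+\int_{\partial D}f=\int_{c_1}^{c_2}(P_i+P_e)\,dc$. By the coarea formula
for functions of bounded variation, this equals $\int_{c_1}^{c_2}\Per\{u>c\}\,dc$; see
\cite[Chapter 5]{EG} for both facts. Together with \eqref{eqIso} this proves
\eqref{eqPer}.

Finally, testing with $(u-c)_+$ gives
\[
\int_D(u-c)_+\,Lu=\int_c^{c_*}A+\beta\int_{\partial D}u\,(u-c)_+ ,
\]
and \eqref{eqFlux} follows by differentiation in $c$.
\end{proof}

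\section{Green iterates and the heat flow\\ of geodesic balls in model spaces}
\label{secModel}

In this section $L$ is the Robin operator of $B_R^w$.

\subsection{Quotients of Green iterates}

Fix $h>0$ and consider the Green operator $G=(1+hL)^{-1}$. It preserves the class of
smooth radial functions which are positive on the closed ball. Indeed,
$f\geq\varepsilon v_\infty$ implies $Gf\geq\varepsilon v_\infty/(1+h\lambda)$. The next
lemma is the Robin counterpart of the lemma of Sato \cite{Sa} used in \cite{HMP}.

\begin{lemma}\label{lemSato}
Let $f$ and $g$ belong to this class. If $g/f$ is nonincreasing, then so is $Gg/Gf$.
\end{lemma}

\begin{proof}
Put $f_1=Gf$, $g_1=Gg$ and $W=S(f_1g_1'-f_1'g_1)=Sf_1^2\,(g_1/f_1)'$. We have $W(0)=0$,
and $W(R)=0$ by the boundary condition. From $h\Delta f_1=f_1-f$ and
$h\Delta g_1=g_1-g$ we obtain
\begin{equation}\label{eqWronski}
hW'=Sff_1\Big(\frac{g_1}{f_1}-\frac gf\Big).
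\end{equation}
Suppose that $\{W>0\}$ has a component $(r_1,r_2)$. As $W$ vanishes at both ends, there
are $s_1<s_2$ in this interval with $W'(s_1)>0>W'(s_2)$. But the last factor in
\eqref{eqWronski} is increasing on $(r_1,r_2)$, a contradiction. So $W\leq0$.
\end{proof}

\begin{proposition}\label{propIterates}
Let $v_k=G^k1$. For $0\leq j\leq k$, the quotients $v_k/v_j$ and $v_\infty/v_k$ are
nonincreasing on $[0,R]$.
\end{proposition}

\begin{proof}
Since $-h\Delta v_1=1-v_1\geq0$, the function $v_1=v_1/v_0$ is nonincreasing. By
Lemma~\ref{lemSato} and induction so is each $v_{k+1}/v_k$, and hence each $v_k/v_j$.
Likewise $v_\infty/v_0$ is nonincreasing and $Gv_\infty$ is a multiple of $v_\infty$, so
the same induction applies to $v_\infty/v_k$.
\end{proof}

\subsection{Quotients of temperatures}

Let $v(t)=e^{-tL}1$ be the temperature of the model ball. It is radial and smooth on
$(0,\infty)\times\overline{B_R^w}$. Since $1\geq v_\infty$, it satisfies
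\begin{equation}\label{eqLower}
v(t)\geq e^{-\lambda t}v_\infty(R)>0 .
\end{equation}

\begin{theorem}\label{thmModel}
For $0<s\leq t$ and $0<r\leq R$,
\[
0<\ell_{v(s)}(r)\leq\ell_{v(t)}(r)\leq\ell_\infty(r).
\]
\end{theorem}

\begin{proof}
The first inequality follows from $\Delta v(s)<0$, see Lemma~\ref{lemAdm}. By the
spectral theorem, $(1+hL)^{-\lfloor\tau/h\rfloor}1\to v(\tau)$ in $L^2$ as $h\to0$. Along
a sequence, the convergence holds almost everywhere for both $\tau=s$ and $\tau=t$.
Proposition~\ref{propIterates} then shows that the continuous functions $v(t)/v(s)$
and $v_\infty/v(t)$ are nonincreasing. These are the other two inequalities.
\end{proof}

\section{Heat content and moment comparison theorems}\label{secComp}

We first prove an inequality at a fixed time, and then apply it along the heat flow.
The last subsection treats stability. Throughout, $\{D,B_R^w,\theta\}$ is an
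isoperimetric constellation.

\subsection{A weighted inequality of Barta type}

Let $f$ and $g$ be positive smooth radial functions on the closed model ball whose
slopes $\phi=\ell_f$ and $\psi=\ell_g$ satisfy
\begin{equation}\label{eqOrder}
0\leq\phi\leq\psi\leq\beta .
\end{equation}
Put
\[
\omega=\frac gf,\qquad \delta=\psi-\phi=-\frac{\omega'}{\omega},\qquad
\chi=-\omega\Big(\frac{\Delta f}{f}+\frac{\Delta g}{g}\Big).
\]
For an admissible function $u$ on $D$ we define
\[
\Lambda(u;f,g)=\int_D\omega(\rho_u)\,u\,Lu-\frac12\int_D\chi(\rho_u)\,u^2 .
\]
In formulas involving a level $c\in(0,c_*)$, all radial functions are evaluated at
$r(c)>0$. We use the nonnegative quantities
\[
q=\frac{A(c)}{cS},\qquad z=-c\,r'(c),\qquad x=\sqrt{qz},\qquad y=\frac{P_e(c)}{S}.
\]
Inequality \eqref{eqCS} says that $P_i\leq Sx$. So \eqref{eqPer} gives, for almost
every $c$,
\begin{equation}\label{eqXY}
x+y-1\geq\frac{\Per\{u>c\}}{S}-1\geq0 .
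\end{equation}

\begin{proposition}\label{propBarta}
We have $\Lambda(u;f,g)=\int_0^{c_*}c\,\omega S\,\Gamma\,dc$, where
\begin{equation}\label{eqGamma}
\Gamma=\big(\sqrt q-\phi\sqrt z\big)^2+\delta(1-x)^2+\beta\delta zy
+2(\beta-\psi)y+2\psi(x+y-1).
\end{equation}
All five terms are nonnegative. In particular $\Lambda(u;f,g)\geq0$.
\end{proposition}

\begin{proof}
The function $\Theta(c)=c\,\omega(r(c))$ is absolutely continuous and vanishes at $0$.
It satisfies
\[
\Theta'=\omega(1+\delta z)\geq0,\qquad (c\,\Theta)'=c\,\omega(2+\delta z).
\]
Multiply \eqref{eqFlux} by $\Theta'$ and integrate. By Tonelli's theorem,
\begin{equation}\label{eqFirst}
\begin{aligned}
\int_D\omega(\rho_u)\,u\,Lu
&=\int_0^{c_*}\Theta'A\,dc+\beta\int_{\partial D}u\,\Theta(u)
=\int_0^{c_*}\big(\Theta'A+\beta\,(c\,\Theta)'P_e\big)\,dc\\
&=\int_0^{c_*}c\,\omega S\,\big[(1+\delta z)q+\beta(2+\delta z)y\big]\,dc .
\end{aligned}
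\end{equation}
On the other hand, \eqref{eqRiccati} and $\delta(\phi+\psi)=\psi^2-\phi^2$ give
\[
\chi=\frac{\big(\omega S(\phi+\psi)\big)'}{S}-2\omega\phi^2 .
\]
Both summands are bounded. We apply the first formula in \eqref{eqTwoWays} to the
first summand and the second formula to the second. This yields
\begin{equation}\label{eqSecond}
\frac12\int_D\chi(\rho_u)\,u^2=\int_0^{c_*}c\,\omega S\,\big[\phi+\psi-\phi^2z\big]\,dc .
\end{equation}
The difference of the brackets in \eqref{eqFirst} and \eqref{eqSecond} is
\[
(q+\phi^2z-2\phi)+\delta(x^2-1)+2\beta y+\beta\delta zy .
\]
Now substitute $q+\phi^2z=(\sqrt q-\phi\sqrt z)^2+2\phi x$ and
$x^2-1=(1-x)^2+2(x-1)$. Since $\phi+\delta=\psi$, we arrive at \eqref{eqGamma}. The signs
follow from \eqref{eqOrder} and \eqref{eqXY}.
\end{proof}

\begin{remark}
For $f=g=v_\infty$ the proposition reads $\mathcal E(u,u)\geq\lambda\int u^2$, and its
proof is a form of the Bossel--Daners argument \cite{Bo,Da}. The use of \eqref{eqCS} is
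as in Talenti's work \cite{Ta}. The new point is that a nonconstant weight $g/f$ is
allowed, as long as the two slopes are ordered.
\end{remark}

\subsection{Comparison of heat contents and moment spectra}

\begin{theorem}\label{thmMain}
Let $\{D,B_R^w,\theta\}$ be an isoperimetric constellation, and assume that $B_R^w$ is
$\beta$-balanced. Then
\[
Q_D(T)\leq\theta\,Q_{B_R^w}(T)\qquad\text{for all }T>0.
\]
If equality holds for some $T>0$, then $\Per(D)=\theta\Vol(\partial B_R^w)$.
\end{theorem}

\begin{proof}
Let $u$ and $v$ be the temperatures of $D$ and of $B_R^w$. For $0<t\leq T/2$ take
\[
f=v(t),\qquad g=v(T-t),\qquad \omega_t=\frac{v(T-t)}{v(t)} .
\]
Since $t\leq T-t$, Theorem~\ref{thmModel} and the balance condition give
\eqref{eqOrder}. In particular $\omega_t$ is nonincreasing in $r$. The heat equation for
$v$ shows that $\partial_t\omega_t$ is the function $\chi$ associated with $f$ and $g$.
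Define
\[
J(t)=\int_Du(t)^2\,\omega_t(\rho_{u(t)}).
\]
This is a rearranged version of the quadratic relative entropy of \cite{MMP}.

For $\rho\in\mathcal R$ let $j_\rho(t)=\int_Du(t)^2\omega_t(\rho)$. This function is $C^1$,
with
\[
j_\rho'(t)=\int_Du(t)^2\,(\partial_t\omega_t)(\rho)-2\int_D\omega_t(\rho)\,u(t)\,Lu(t).
\]
On compact subintervals of $(0,T/2]$ the derivative is bounded independently of $\rho$.
By Lemma~\ref{lemLevel}(2) we have $J=\max_{\rho\in\mathcal R}j_\rho$, so $J$ is locally
Lipschitz. Let $t\in(0,T/2)$ be a point where $J$ is differentiable, and fix
$\rho=\rho_{u(t)}$. Then $J-j_\rho$ has a minimum at $t$. Hence, by Lemma~\ref{lemAdm}
and Proposition~\ref{propBarta},
\begin{equation}\label{eqJ}
J'(t)=j_\rho'(t)=-2\Lambda\big(u(t);v(t),v(T-t)\big)\leq0 .
\end{equation}
Thus $J$ is nonincreasing.

Since $\omega_{T/2}=1$, formula \eqref{eqBasic} gives $J(T/2)=Q_D(T)$. As $t\to0$ we have
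$v(t)\to1$ in $L^2$, and so $\omega_t\to v(T)$ in $L^1$ by \eqref{eqLower}. Using $u\leq1$
we obtain
\begin{equation}\label{eqEnds}
\lim_{t\to0}J(t)\leq\lim_{t\to0}\int_0^R\omega_tS\,dr=\int_0^Rv(T)\,S\,dr
=\theta\,Q_{B_R^w}(T).
\end{equation}
This proves the inequality.

If equality holds, then $J$ is constant, and $\Lambda$ vanishes in \eqref{eqJ} for some
$t$. By Theorem~\ref{thmModel}, $\psi>0$ on $(0,R]$. So \eqref{eqGamma} and \eqref{eqXY}
give $\Per\{u(t)>c\}=S(r(c))$ for almost every $c$. As $c\downarrow0$ these sets increase
to $D$. Lower semicontinuity of the perimeter yields $\Per(D)\leq S(R)$, and
\eqref{eqIso} gives the opposite inequality.
\end{proof}

\begin{corollary}\label{corMoments}
Under the same assumptions,
\[
\A_k(D)\leq\theta\,\A_k(B_R^w)\quad\text{for all }k\geq1,
\qquad\text{and}\qquad\lambda_1(D)\geq\lambda_1(B_R^w).
\]
Equality for one of these moments implies $\Per(D)=\theta\Vol(\partial B_R^w)$.
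\end{corollary}

\begin{proof}
The statements on moments follow from \eqref{eqBasic}, Theorem~\ref{thmMain} and the
continuity of the heat contents. The first eigenspace contains a nonzero nonnegative
function, so it is not orthogonal to $1$. Hence
$\lambda_1(D)=-\lim_{t\to\infty}t^{-1}\log Q_D(t)$, and likewise for the ball.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmA} and \ref{thmB}]
Apply Theorem~\ref{thmMain} and Corollary~\ref{corMoments} to cases (1) and (2) of
Remark~\ref{remExamples}. In case (1), equality makes $D$ an isoperimetric set. It then
agrees with a geodesic ball up to a null set, and being Lipschitz it is that ball.
\end{proof}

\begin{remark}
In a model space whose centered balls are isoperimetric, the balance condition is
also necessary. Suppose that $\ell_\infty(r)>\beta$ for some $r<R$. Using $v_\infty$ as a
test function on $B_r^w$ gives $\lambda_1(B_r^w)<\lambda_1(B_R^w)$. Let $D$ be the union of
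$B_r^w$ and an annulus at positive distance from it, with $\Vol(D)=\Vol(B_R^w)$. Then
$Q_D(t)>Q_{B_R^w}(t)$ for large $t$.
\end{remark}

\subsection{Stability in Euclidean space}

Now let $N=M_w^m=\R^m$ and $\theta=1$. We use the theorem of Fusco, Maggi and Pratelli
\cite{FMP}: there is a constant $C_m$ such that
\begin{equation}\label{eqFMP}
\alpha(E)^2\leq C_m\Big(\frac{\Per(E)}{S(r)}-1\Big)
\qquad\text{whenever }\Vol(E)=V(r)>0.
\end{equation}
The idea of passing the asymmetry of $D$ on to level sets goes back to Hansen and
Nadirashvili \cite{HN}. Put $\gamma_m=(C_m+16m^2)^{-1}$ and $c_m=m\gamma_m/4$, and let
$\kappa$ be as in Theorem~\ref{thmC}.

\begin{proposition}\label{propStab}
In the setting of Proposition~\ref{propBarta}, assume also that $\psi(r)\leq\beta r/R$.
Then
\[
\Lambda(u;f,g)\geq\kappa\,\alpha(D)^2\int_Du^2\,\omega(\rho_u).
\]
\end{proposition}

\begin{proof}
Let $Z$ be the set of levels $c\in(0,c_*)$ at which \eqref{eqXY} holds and
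$z\leq1/(2\beta)$. We first show that
\begin{equation}\label{eqSlow}
\Gamma\geq\gamma_m\beta\,\alpha(D)^2\qquad\text{on }Z.
\end{equation}
Suppose that $x\geq3/4$. Then $z>0$ and $\phi z\leq1/2$, so the first term of
\eqref{eqGamma} equals $(x-\phi z)^2/z\geq\beta/8$. This suffices, since $\alpha(D)\leq2$
and $\gamma_m\leq1/64$.

Suppose that $x<3/4$. Then $y\geq1/4$ and $y\geq x+y-1$. The last two terms of
\eqref{eqGamma} give
\begin{equation}\label{eqTwoBounds}
\Gamma\geq2\beta(x+y-1)\qquad\text{and}\qquad
\Gamma\geq\frac\beta2\Big(1-\frac rR\Big).
\end{equation}
Let $E=\{u>c\}$. Comparing $D$ with the ball of radius $R$ concentric with an optimal
ball for $E$, we find
\[
\alpha(D)\leq\alpha(E)+2\big(1-(r/R)^m\big)\leq\alpha(E)+2m(1-r/R).
\]
By \eqref{eqFMP}, \eqref{eqXY} and \eqref{eqTwoBounds},
\[
\alpha(D)^2\leq2C_m(x+y-1)+8m^2(1-r/R)\leq(C_m+16m^2)\,\Gamma/\beta .
\]
This proves \eqref{eqSlow}.

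We next show that $Z$ carries a fixed share of the weighted norm of $u$. Put
$H(r)=\int_0^r\omega S$ and $h(r)=e^{8\beta r}H(r)$, so that $h'\geq8\beta h$. The absolutely
continuous function $c^2h(r(c))$ vanishes at $0$ and at $c_*$, and its derivative is
$c\,(2h-h'z)$. Therefore
\[
2\int_0^{c_*}c\,h\,dc=\int_0^{c_*}c\,h'z\,dc\geq4\int_{(0,c_*)\setminus Z}c\,h\,dc .
\]
So $Z$ carries at least half of $\int_0^{c_*}c\,h\,dc$. With \eqref{eqTwoWays} this gives
\[
\int_Zc\,H\,dc\geq\frac12e^{-8\beta R}\int_0^{c_*}c\,H\,dc
=\frac14e^{-8\beta R}\int_Du^2\,\omega(\rho_u).
\]
Finally, $-\omega'/\omega\leq\beta$ implies
$H\leq e^{\beta R}\omega V\leq e^{\beta R}(R/m)\,\omega S$. Hence
\[
\Lambda(u;f,g)\geq\gamma_m\beta\,\alpha(D)^2\int_Zc\,\omega S\,dc
\geq\frac{m\gamma_m\beta}{4R}\,e^{-9\beta R}\,\alpha(D)^2\int_Du^2\,\omega(\rho_u).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
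By Theorem~\ref{thmModel} and Lemma~\ref{lemBalance}, Proposition~\ref{propStab} applies
to $f=v(t)$ and $g=v(T-t)$. So \eqref{eqJ} improves to $J'\leq-2\kappa\,\alpha(D)^2J$ almost
everywhere on $(0,T/2)$. Integrating and using \eqref{eqEnds}, we get
\[
Q_D(T)=J(T/2)\leq e^{-\kappa\,\alpha(D)^2T}\,Q_B(T).
\]

It remains to see that the power is optimal. By the spectral theorem,
$Q_D'(0)=-\mathcal E(1,1)=-\beta\Per(D)$. An estimate of the same form with $\alpha(D)^p$ in
place of $\alpha(D)^2$ would therefore bound $\Per(D)-\Per(B)$ from below by a positive
multiple of $\alpha(D)^p$. For ellipsoids tending to $B$ this difference is
$O(\alpha(D)^2)$. Hence $p\geq2$.
\end{proof}

\end{document}
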